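# Valid Credible Intervals for Log-Concave Priors without a Bernstein–von Mises Theorem

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study Gaussian regression with an infinite-dimensional parameter and a series prior whose coefficients have an arbitrary even log-concave density. This includes Gaussian, Besov and uniform priors. We prove that equal-tailed credible intervals have asymptotic coverage at least their nominal level, uniformly over all continuous linear functionals and over compact sets of sufficiently regular truths. The intervals are not inflated, and the posterior need not be approximately normal. Coverage comes from the Gaussian isoperimetric inequality.

The Bernstein–von Mises theorem (BvM) is the equality case: coverage is asymptotically exact at one level if and only if a renormalized BvM holds.

The results apply to every injective linear inverse problem, however ill-posed, and to Darcy's problem with a prior that is neither truncated nor rescaled. For Laplace priors in linear problems, the condition on the truth is sharp.

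## 1. Introduction

Let $\mathcal X\subset\mathbb R^d$ be a bounded domain, and let a forward map $\theta\mapsto\mathcal G_\theta$ send a separable Hilbert space $\mathbb H$ to real functions on $\mathcal X$. The data $\mathcal D_N=((X_i,Y_i))_{i\le N}$ are
$$Y_i=\mathcal G_{\theta_0}(X_i)+\varepsilon_i,$$
with uniform design points and standard normal errors, all independent. Given a prior $\Pi$ and a continuous linear functional $\Psi\ne0$, let $q_N(p)$ be the posterior $p$-quantile of $\Psi\theta$. We ask when the credible interval
$$I_N=[\,q_N(\alpha/2),\ q_N(1-\alpha/2)\,]$$
is a confidence interval. The established way to answer this is by normal approximation.

**Definition 1.1.** Let $\hat\Psi_N=q_N(1/2)$. A *renormalized BvM* holds if there are $\sigma_N>0$, possibly depending on the design but not on the errors, such that
$$\mathcal L\big((\Psi\theta-\hat\Psi_N)/\sigma_N\mid\mathcal D_N\big)\overset d\to\mathcal N(0,1)\ \text{ in probability},\qquad(\hat\Psi_N-\Psi\theta_0)/\sigma_N\overset d\to\mathcal N(0,1).$$

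The notion is due to Rømer [25], who centres at the posterior mean and takes $\sigma_N$ deterministic. Semi-parametric BvM theorems [11, 19, 20, 21] have $\sigma_N\asymp N^{-1/2}$ and need positive efficient information. That requirement can fail in Darcy's problem, where $\mathcal G_\theta=u_\theta$ solves
$$\nabla\cdot(e^\theta\nabla u)=f\ \text{ in }\mathcal X,\qquad u=g\ \text{ on }\partial\mathcal X.\tag{1}$$
Nickl and Paternain [22] showed that the information vanishes for large classes of smooth functionals, and Liu, Chang and Hu [17] quantified the resulting loss of rate.

Rømer [25] obtained a renormalized BvM for (1) with very smooth truths and functionals, and a rescaled Gaussian prior truncated at a small power of $N$. For infinite-dimensional Gaussian priors, conservative coverage was proved by Knapik, van der Vaart and van Zanten [16] in diagonal linear problems. Baek and Papagiannouli [5] proved it in non-linear problems under smoothness and compatibility conditions. All these arguments identify a Gaussian law close to the posterior.

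Two of the three standard families of priors for inverse problems [12], the Besov and the uniform priors, are not Gaussian. Contraction rates are known for Besov priors [1, 2]. However, a functional that is not $\sqrt N$-estimable can depend on directions which the data do not resolve, and there the posterior keeps the shape of the prior. We know of no earlier guarantee of nominal coverage in this situation.

We give an argument that does not use the shape of the posterior. For Darcy's problem, it yields the following special case of Theorem 3.3. Here $(\lambda_j,\phi_j)$ are the Dirichlet eigenpairs of $-\Delta$, and $H^\gamma_\Delta$ is the associated Sobolev scale.

**Theorem 1.2.** *Let $d\ge2$, let $f>0$, and let $\beta\ge(d+2)^2$ be an integer. Let $\Pi$ be the law of $\sum_j\lambda_j^{-\beta/2}\xi_j\phi_j$, where the $\xi_j$ are i.i.d. with any positive, even, log-concave density. For $\gamma>\beta+d/2$ and $R>0$,*
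$$\liminf_{N\to\infty}\ \inf_{\|\theta_0\|_{H^\gamma_\Delta}\le R}\ \inf_{\Psi\neq0}\ \mathbb P_{\theta_0}(\Psi\theta_0\in I_N)\ge1-\alpha .$$
*The functionals include averages and point values, for which $I_N$ has length $O_P\big(N^{-\frac12+\frac{d+3}{2\beta-2d-1}}\big)$.*

In a linear model with a log-concave prior, the probit of any posterior probability is a 1-Lipschitz function of the data. If the prior is symmetric about the truth, the probit of $\Pi(\Psi\theta>\Psi\theta_0\mid\mathcal D_N)$ is also odd in the errors. Gaussian isoperimetry then bounds its tails by those of $\mathcal N(0,1)$, which is the coverage statement. A second inequality lets us replace the prior by one that is symmetric about the truth. Examining near-equality shows that exact coverage occurs only under Definition 1.1.

Section 2 contains the general theory, and Section 3 treats linear problems and Darcy's problem. The proofs follow the discussion in Section 4. The external results (G1)–(G5) are stated at the end.

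## 2. Main Results

### 2.1 Notation

*Frequentist model.* Let $(e_j)$ be an orthonormal basis of $\mathbb H$, and write $h_j=\langle h,e_j\rangle_{\mathbb H}$. Let $\mathcal G:\mathbb H\to C(\bar{\mathcal X})$ be continuous. Put $\varepsilon=(\varepsilon_i)_{i\le N}$. For a function $w$, put $w(X)=(w(X_i))_{i\le N}$ and
$$L_N(w)=\langle\varepsilon,w(X)\rangle-\tfrac12|w(X)|^2 .$$
We write $\mathbb P,\mathbb E$ for probability and expectation under $\theta_0$, and $\Phi,\varphi$ for the standard normal distribution function and density.

*Bayesian model.* Fix an even log-concave probability density $\pi$ on $\mathbb R$, and $\tau_j>0$ with $\sum\tau_j^2<\infty$. The prior is
$$\Pi=\mathcal L\Big(\sum_j\tau_j\xi_je_j\Big),\qquad\xi_j\overset{\rm iid}\sim\pi .$$
Let $\Pi^0$ and $\Pi^N$ be the prior and posterior laws of $h=\theta-\theta_0$, so that
$$d\Pi^N(h)\propto e^{L_N(\mathcal G_{\theta_0+h}-\mathcal G_{\theta_0})}\,d\Pi^0(h).$$
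These measures are equivalent. Hence the posterior law of $\Psi\theta$ is continuous and has unique quantiles.

*Ground truths.* Write $\theta_0=\sum_j\tau_ja_je_j$.

**Definition 2.1.** A set $\Theta_0\subset\mathbb H$ is *admissible* if its coefficient sequences $a=(a_j)$ form a compact subset of $\ell^1$, and every $a_j$ lies in the interior of $\{\pi>0\}$.

Fix an admissible $\Theta_0$. By compactness, $\sum_{j>J}|a_j|\to0$ uniformly as $J\to\infty$. Also, $\bar a=\max_{\Theta_0}\|a\|_\infty$ is attained. So there are $\eta_0,L>0$ such that $\log\pi$ is $L$-Lipschitz on $[-\bar a-\eta_0,\bar a+\eta_0]$.

*Limit notation.* Both $\theta_0\in\Theta_0$ and $\Psi$ may vary arbitrarily with $N$. Statements proved for all such sequences are uniform in $\theta_0$ and $\Psi$. Constants, including those in $\lesssim$, do not depend on $N$ or $\theta_0$.

### 2.2 Hypotheses

The following are assumed for every sequence of truths in $\Theta_0$.

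**Hypothesis 1.** For all $j$ and $\eta>0$, we have $\Pi^N(|h_j|>\eta)\overset P\to0$.

**Hypothesis 2.** There is a bounded linear map $\mathbb I=\mathbb I_{\theta_0}:\mathbb H\to C(\bar{\mathcal X})$ such that the linearized posterior $d\Pi^N_{\rm lin}\propto e^{L_N(\mathbb Ih)}\,d\Pi^0$ satisfies $d_{\rm TV}(\Pi^N,\Pi^N_{\rm lin})\overset P\to0$.

Neither hypothesis involves $\Psi$, or the range or spectrum of the information operator $\mathbb I^*\mathbb I$.

### 2.3 Inequalities for Log-Concave Posteriors

Let $\mu$ be a log-concave probability measure on $\mathbb H$, and let $A:\mathbb H\to\mathbb R^N$ be bounded and linear. Define the probability measures
$$d\nu_y(h)\propto e^{-|y-Ah|^2/2}\,d\mu(h),\qquad y\in\mathbb R^N .$$
Thus $\nu_\varepsilon$ is the posterior in a linear model whose true parameter is $0$.

**Lemma 2.2.** *If $0<\mu(B)<1$, then $y\mapsto\Phi^{-1}(\nu_y(B))$ is 1-Lipschitz.*

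For a flat prior, this is an inequality of Bakry and Ledoux [6]. For log-concave priors, it is a form of the privacy bound of Gopi, Lee and Liu [14]. We include a proof because we need the equality case.

**Theorem 2.3.** *Let $\mu$ be symmetric, and let $\Psi$ not vanish $\mu$-almost surely. Then $T(y)=\Phi^{-1}(\nu_y(\Psi h>0))$ is odd and 1-Lipschitz, and*
$$\mathbb P(T(\varepsilon)>z)\le1-\Phi(z),\qquad z\ge0 .$$
*Hence the equal-tailed $(1-\alpha)$-credible interval of $\nu_\varepsilon$ contains $0$ with probability at least $1-\alpha$.*

Symmetry alone is not enough. For $A=1$ and $\mu=\frac12\mathcal N(-R,1)+\frac12\mathcal N(R,1)$ on $\mathbb R$, we have $\nu_y(h>0)\to1_{\{y>0\}}$ for $y\ne0$ as $R\to\infty$, so coverage tends to zero.

To move the truth away from the centre of the prior, we use that the data, on average, pull every coordinate towards the centre.

**Lemma 2.4.** *Suppose the coordinates $h_j$ are independent, symmetric and log-concave under $\mu$. For every $j$ and every non-decreasing $F\ge0$,*
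$$\mathbb E\int F(|h_j|)\,d\nu_\varepsilon\le\int F(|h_j|)\,d\mu .$$

From now on, $Ah=(\mathbb Ih)(X)$, and the results above are applied conditionally on the design.

**Lemma 2.5 (Symmetrization).** *Let $J\ge0$ and $0<\eta\le\eta_0$. There is a non-random $\mu$ as in Lemma 2.4, with non-degenerate coordinates, such that*
$$\mathbb E\,d_{\rm TV}(\Pi^N_{\rm lin},\nu_\varepsilon)\le\mathbb E\,\Pi^N_{\rm lin}\big(|h_j|>\eta\tau_j\text{ for some }j\le J\big)+2LJ\eta+4\pi(0)\sum_{j>J}|a_j| .$$

The last term depends on neither $N$ nor the forward map. This is why the degree of ill-posedness plays no role below.

### 2.4 Validity of Credible Sets

In this section we grant Hypotheses 1 and 2.

**Theorem 2.6 (Credible Intervals).** *For every $\alpha\in(0,1)$,*
$$\liminf_{N\to\infty}\ \inf_{\theta_0\in\Theta_0}\ \inf_{\Psi\in\mathbb H^*\setminus\{0\}}\mathbb P_{\theta_0}(\Psi\theta_0\in I_N)\ge1-\alpha .$$

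For $\alpha<1/2$, any closed interval of credibility $1-\alpha$ contains $[q_N(\alpha),q_N(1-\alpha)]$. Its asymptotic coverage is therefore at least $1-2\alpha$, however it is chosen.

**Remark 1.** For fixed $N$, the posterior law of $\theta_j/\tau_j$ tends to $\pi$ as $j\to\infty$. For non-Gaussian $\pi$, the theorem thus covers functionals whose posterior stays away from every normal law.

**Remark 2.** Some regularity of the truth is necessary. If $\sum a_j^2=\infty$, then $\inf_\Psi\mathbb P_{\theta_0}(\Psi\theta_0\in I_N)=0$ for every $N$ and every forward map.

Rømer [25] showed that a renormalized BvM gives exact coverage. Our second main result supplies the converse.

**Theorem 2.7 (Exact Coverage).** *For any sequence of truths in $\Theta_0$ and of non-zero functionals, the following are equivalent:*

1. *$\mathbb P(\Psi\theta_0\in I_N)\to1-\alpha$ for one $\alpha\in(0,1)$.*
2. *$\mathbb P(\Psi\theta_0\in I_N)\to1-\alpha$ for all $\alpha\in(0,1)$.*
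3. *A renormalized BvM holds.*

For a vector of functionals, Gromov's waist inequality takes the place of isoperimetry. Put $t_0=\Phi^{-1}(1-1/e)<0.34$.

**Theorem 2.8 (Convex Credible Sets).** *Fix $k\in\mathbb N$ and $t>0$. Let $\Psi:\mathbb H\to\mathbb R^k$ be continuous, linear and onto. Let $C_N(t)$ be the intersection of all closed convex sets that contain $\Psi\theta$ with posterior probability at least $\Phi(t+t_0)$. Then, uniformly in $\theta_0\in\Theta_0$ and $\Psi$,*
$$\liminf_{N\to\infty}\mathbb P\big(\Psi\theta_0\in C_N(t)\big)\ge\mathbb P(\chi^2_k\le t^2).$$

This bounds the coverage of all credible ellipsoids of that level simultaneously. For a Gaussian posterior, $C_N(t)$ is the Wald ellipsoid of [25], with Mahalanobis radius $t+t_0$ in place of $t$.

## 3. Applications

### 3.1 Linear Inverse Problems

**Theorem 3.1.** *Let $\mathcal G:\mathbb H\to C(\bar{\mathcal X})$ be bounded and linear.*

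1. *For all $N$, $\Psi\ne0$ and $a\in\ell^1$, we have $\mathbb P(\Psi\theta_0\in I_N)\ge1-\alpha-6\sqrt{\pi(0)\|a\|_1}$.*
2. *If $\mathcal G$ is injective, then Hypotheses 1 and 2 hold for every admissible $\Theta_0$. Hence so do Theorems 2.6–2.8.*

No relation between $\mathcal G$ and the basis of the prior is required. For the Laplace prior, every $\theta_0$ with $a\in\ell^1$ is admissible, and this condition cannot be weakened.

**Theorem 3.2.** *Let $\pi(t)=e^{-|t|}/2$, and let $\theta_0\in\mathbb H$ have $a\notin\ell^1$. There is an injective bounded linear $\mathcal G$ such that $\liminf_N\inf_\Psi\mathbb P(\Psi\theta_0\in I_N)=0$ for all $\alpha\in(0,1)$.*

### 3.2 Darcy's Problem

Let $\mathcal X$ be smooth and $d\ge2$. Let $\mathcal G_\theta=u_\theta$ solve (1), where $g\in C^\infty(\partial\mathcal X)$, $f\in C^\infty(\bar{\mathcal X})$ and $\min f>0$. The space $H^s_\Delta$ has squared norm $\sum_j\lambda_j^s\langle\theta,\phi_j\rangle_{L^2}^2$. Fix an integer $\beta\ge(d+2)^2$, and set
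$$r=\beta-d-\tfrac12,\qquad\mathbb H=H^{r+d/2}_\Delta,\qquad e_j=\lambda_j^{-r/2-d/4}\phi_j,\qquad\tau_j=\lambda_j^{-(d+1)/4}.$$
Weyl's law $\lambda_j\asymp j^{2/d}$ gives $\sum\tau_j^2<\infty$, and $\Pi$ is the law of $\sum_j\lambda_j^{-\beta/2}\xi_j\phi_j$. The space $\mathbb H$ embeds in the Hölder space $C^r(\bar{\mathcal X})$, and its elements vanish on $\partial\mathcal X$. So $\mathbb H^*$ contains all $L^2$ averages, and the point values of $\theta$ and of its derivatives of order less than $r$.

**Theorem 3.3.** *For every even log-concave $\pi$ and every admissible $\Theta_0$, Hypotheses 1 and 2 hold. Hence so do Theorems 2.6–2.8. Moreover, with probability tending to one,*
$$\operatorname{diam}(I_N)\le2N^{-\frac12+\frac{d+3}{2r}}$$
*for all $\Psi$ satisfying $|\Psi h|\le\|h\|_\infty$ on $\mathbb H$.*

By Cauchy–Schwarz, closed balls of $H^\gamma_\Delta$ with $\gamma>\beta+d/2$ are admissible if $\pi$ is positive. This gives Theorem 1.2. If $\pi$ has bounded support, small balls are admissible. By Remark 2, the conclusion of Theorem 2.6 fails at every truth in $\mathbb H\setminus H^\beta_\Delta$.

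## 4. Discussion

Theorems 2.6 and 2.7 separate two properties that a BvM delivers together. Validity follows from log-concavity and approximate symmetry. Normal approximation is what makes the coverage exact.

For other non-linear problems, Step 3 in the proof of Theorem 3.3 shows how to check Hypothesis 2. It uses exponential concentration of the posterior on a convex set, and a small linearization error on twice that set. It needs no stability estimate for $\mathbb I$.

The results have limits. The prior must undersmooth the truth, so we claim neither adaptation nor minimax length. The bound $\beta\ge(d+2)^2$ is not optimized, and exceeds the value 14 used in [25] for truncated Gaussian priors. Finally, the proofs rely on Gaussian errors.

## Proofs for Section 2.3

Throughout, $G\sim\mathcal N(0,1)$. Call a random variable *contracted* if it has the law of $\zeta(G)$ for a non-decreasing 1-Lipschitz function $\zeta$.

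**Lemma A.1.** *Let $S$ be contracted, and let $B$ be an event of probability $\Phi(z)$. Then $\operatorname{Cov}(1_B,S)\le\varphi(z)$. If equality holds, then $S-ES\sim\mathcal N(0,1)$ and $B=\{S-ES>-z\}$ almost surely.*

*Proof.* With $s=\zeta(-z)$,
$$E[1_B(S-s)]\le E(S-s)_+=E[1_{\{G>-z\}}(\zeta(G)-s)].$$
Therefore
$$\operatorname{Cov}(1_B,S)\le\operatorname{Cov}(1_{\{G>-z\}},\zeta(G))=\varphi(z)-\operatorname{Cov}(1_{\{G>-z\}},G-\zeta(G)).$$
The function $x-\zeta(x)$ is continuous and non-decreasing. So the last covariance is non-negative, and vanishes only if that function is constant. Equality in the first display then forces $B=\{S>s\}$. ∎

*Proof of Lemma 2.2.* Fix a unit vector $v$, put $S=\langle v,Ah\rangle$, and let $P$ be the projection onto $v^\perp$. Under $\nu_y$, the law of $S$ is proportional to $e^{-(s-\langle v,y\rangle)^2/2}\varrho(ds)$, where $\varrho$ is the image of $e^{-|P(y-Ah)|^2/2}d\mu(h)$ under $S$. By (G1), $\varrho$ is log-concave. By (G2), $S$ is contracted.

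The measure $\nu_{y+tv}$ is the tilt of $\nu_y$ by $e^{tS}$. Hence Lemma A.1 gives
$$\frac d{dt}\Big|_{t=0}\Phi^{-1}(\nu_{y+tv}(B))=\frac{\operatorname{Cov}_{\nu_y}(1_B,S)}{\varphi(\Phi^{-1}(\nu_y(B)))}\le1 \tag{2}$$
for all $y$ and $v$. ∎

*Proof of Theorem 2.3.* The law of $\Psi h$ under $\mu$ is symmetric, log-concave and not a point mass, so it has a density. Since $\nu_{-y}$ is the reflection of $\nu_y$, the function $T$ is odd. Thus $\{T\le0\}$ has Gaussian measure at least $1/2$. By Lemma 2.2, its $z$-neighbourhood lies in $\{T\le z\}$, and (G3) gives the tail bound. The credible interval contains $0$ exactly when $|T(\varepsilon)|\le\Phi^{-1}(1-\alpha/2)$. ∎

*Proof of Lemma 2.4.* The function $Z(y)=\int e^{\langle y,Ah\rangle-|Ah|^2/2}d\mu(h)$ is even and log-convex. So $1/Z$ is even, bounded and log-concave. Let $\varphi_N$ be the standard normal density on $\mathbb R^N$. Then
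$$\mathbb E\,\frac{d\nu_\varepsilon}{d\mu}(h)=\int\frac{\varphi_N(y-Ah)}{Z(y)}\,dy=:\omega(Ah),$$
and $\omega$ is even and log-concave by (G1).

Write $Ah=h_jAe_j+W$. Under $\mu$, the vector $W$ is symmetric, log-concave and independent of $h_j$. By (G1) again, $\omega_j(t)=E_\mu\,\omega(tAe_j+W)$ is even and log-concave, hence non-increasing in $|t|$. Also $\int\omega_j(h_j)\,d\mu=1$. Chebyshev's association inequality gives
$$\mathbb E\int F(|h_j|)\,d\nu_\varepsilon=\int F(|h_j|)\,\omega_j(h_j)\,d\mu\le\int F(|h_j|)\,d\mu .\qquad∎$$

*Proof of Lemma 2.5.* Under $\Pi^0$, the variables $t_j=h_j/\tau_j$ are independent with densities $\pi(t+a_j)$. Under $\mu$, let them be independent, uniform on $[-\eta,\eta]$ for $j\le J$, and with densities
$$\pi\big((|t|-|a_j|)_+\big)/m_j,\qquad m_j=1+2\pi(0)|a_j|,$$
for $j>J$. These laws are symmetric and log-concave, with bounded second moments, so $\mu$ lives on $\mathbb H$. Put
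$$\rho_j(t)=e^{-L\eta}\,\frac{\pi(t+a_j)}{\pi(a_j)}\quad(j\le J),\qquad\rho_j(t)=\frac{\pi(t+a_j)}{\pi((|t|-|a_j|)_+)}\quad(j>J),$$
with $0/0=0$, and let $\rho=\prod_j\rho_j(t_j)$. Under $\mu$, all factors lie in $[0,1]$, and those with $j\le J$ are at least $1-2L\eta$.

Let $\mathcal E=\{|t_j|\le\eta\text{ for }j\le J\}$. Since $\prod m_j<\infty$, dominated convergence of the finite-dimensional densities shows that $\Pi^0(\cdot\mid\mathcal E)\propto\rho\,\mu$. Hence $\Pi^N_{\rm lin}(\cdot\mid\mathcal E)=\rho\,\nu_\varepsilon/\nu_\varepsilon(\rho)$. Both this measure and $\nu_\varepsilon$ dominate $\rho\,\nu_\varepsilon$, so
$$d_{\rm TV}(\Pi^N_{\rm lin},\nu_\varepsilon)\le\Pi^N_{\rm lin}(\mathcal E^c)+\nu_\varepsilon(1-\rho)\le\Pi^N_{\rm lin}(\mathcal E^c)+2LJ\eta+\sum_{j>J}\nu_\varepsilon(1-\rho_j).$$

For $j>J$, we have $1-\rho_j(t)\le F_j(|t|)$, where
$$F_j(s)=1-\frac{\pi(s+|a_j|)}{\pi((s-|a_j|)_+)}.$$
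This function is non-decreasing, because $\pi$ is log-concave and non-increasing on $[0,\infty)$. By Lemma 2.4,
$$\mathbb E\,\nu_\varepsilon(1-\rho_j)\le\int F_j(|t_j|)\,d\mu=\frac{m_j-1+P(|\xi_1|\le|a_j|)}{m_j}\le4\pi(0)|a_j| .\tag{3}$$
Summing over $j>J$ completes the proof. ∎

## Proofs for Section 2.4

For fixed $J$ and $\eta$, the first term in Lemma 2.5 tends to zero by Hypotheses 1 and 2. Let $J\to\infty$ and $J\eta\to0$ slowly enough. This gives non-random measures $\mu=\mu_N$ with
$$\Delta_N:=\mathbb E\,d_{\rm TV}(\Pi^N,\nu_\varepsilon)\to0 .\tag{4}$$

*Proof of Theorem 2.6.* We have $\Psi\theta_0\in I_N$ if and only if $\Pi^N(\Psi h>0)\in[\alpha/2,1-\alpha/2]$. Suppose $\alpha+2\sqrt{\Delta_N}<1$, and define $z_N>0$ by $1-\Phi(z_N)=\alpha/2+\sqrt{\Delta_N}$. Markov's inequality and Theorem 2.3 give
$$\mathbb P(\Psi\theta_0\notin I_N)\le\mathbb P(|T(\varepsilon)|>z_N)+\sqrt{\Delta_N}\le\alpha+3\sqrt{\Delta_N}.\tag{5}$$
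Otherwise the final bound is trivial. It does not depend on $\Psi$, and (4) holds for every sequence of truths. ∎

*Justification for Remarks 1 and 2.* Fix the data. The posterior density with respect to $\Pi$ is an $L^1(\Pi)$-limit of densities that depend on finitely many coordinates. This gives Remark 1.

For Remark 2, let $\Psi_n\theta=\big(\sum_{j\le n}a_j\theta_j/\tau_j\big)/\sum_{j\le n}a_j^2$, so that $\Psi_n\theta_0=1$. Under the prior, $\Psi_n\theta$ is centred and its variance tends to zero. By absolute continuity, $\Psi_n\theta\to0$ in posterior probability, so both endpoints of $I_N$ tend to $0$ as $n\to\infty$. Apply dominated convergence. ∎

The next lemma is the equality case of Theorem 2.3. We write $d_{\rm BL}$ for the bounded Lipschitz metric.

**Lemma A.2.** *Consider a non-random sequence of triples $(\mu,A,\Psi)$ as in Theorem 2.3. Suppose that $z_N\to z>0$ and $\mathbb P(T(\varepsilon)>z_N)\to1-\Phi(z)$. Then there are unit vectors $v=v_N$ and numbers $\sigma_N>0$ such that*
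$$d_{\rm BL}\big(\mathcal L_{\nu_\varepsilon}(\Psi h/\sigma_N),\ \mathcal N(\langle v,\varepsilon\rangle,1)\big)\overset P\to0 .$$

*Proof. Step 1: $T$ grows at unit speed along most lines in one direction.* Choose a set $E$ of Gaussian measure $1/2$ with $\{T<0\}\subset E\subset\{T\le0\}$. Its $z_N$-neighbourhood lies in $\{T\le z_N\}$, so has measure at most $\Phi(z_N)+o(1)$. By (G3), there are unit vectors $v$ such that $E\,\triangle\,\{\langle v,\cdot\rangle<0\}$ has measure $o(1)$.

Write $\varepsilon=W+Gv$ with $W\perp v$. Independence of $W$ and $G$ gives the following principle, for any sets $B_N$ and fixed $s<s'$. If $\mathbb P(\varepsilon\notin B_N,\ s<G<s')\to0$, then the segment $W+(s,s')v$ meets $B_N$ with probability tending to one.

Apply this to $E$ on $(-\delta,0)$ and to $E^c$ on $(0,\delta)$. As $T$ is 1-Lipschitz and $\delta>0$ is arbitrary, $T(W)\overset P\to0$.

On $\{T(\varepsilon)>z_N\}$ we have $\varepsilon\notin E$ and $T(W)+|G|>z_N$. Hence $\mathbb P(T(\varepsilon)>z_N,\ G\le z)\to0$. Since $\mathbb P(T(\varepsilon)>z_N)\to\mathbb P(G>z)$, it follows that $\mathbb P(T(\varepsilon)\le z_N,\ G>z)\to0$. The principle on $(z,z+\delta)$, together with $T(W+zv)\le T(W)+z$, gives $T(W+zv)\overset P\to z$.

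So there are sets $\Gamma_N\subset v^\perp$ with $\mathbb P(W\in\Gamma_N)\to1$ such that
$$T(y)\to0,\qquad T(y+zv)\to z,\qquad\text{uniformly over }y\in\Gamma_N.\tag{6}$$

*Step 2: normality.* Put $\sigma(y)^2=\int(\Psi h)^2d\nu_y$, and take any $y_N\in\Gamma_N$. Under $\nu_{y_N}$, let $V_N=\Psi h/\sigma(y_N)$, and let $S_N$ be $\langle v,Ah\rangle$ minus its mean. The pair $(V_N,S_N)$ is log-concave. By (G1), every moment of $V_N$ is bounded. Since $S_N$ is centred and contracted, $Ee^{tS_N}\le e^{t^2/2}$ for all $t$.

Let $(V,S)$ be a subsequential weak limit. It is log-concave, all moments converge, and the laws tilted by $e^{tS_N}$ converge to those tilted by $e^{tS}$. Being contracted is a property of the quantile function that passes to weak limits. So $S$ is contracted under each of these tilts.

As $EV^2=1$, either $V$ has a density or it is a constant $\pm1$. In both cases there is no atom at $0$. By (6), the function
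$$H(t)=\Phi^{-1}\big(E[1_{\{V>0\}}e^{tS}]/Ee^{tS}\big)$$
satisfies $H(0)=0$ and $H(z)=z$. In particular, $V$ is not constant. As in (2), $H$ is continuously differentiable with $H'\le1$. Thus $H'(0)=1$, and Lemma A.1 shows that $S\sim\mathcal N(0,1)$ and $\{V>0\}=\{S>0\}$ almost surely.

Suppose the convex support of $(V,S)$ had non-empty interior. The line $S=0$ would meet the interior in an open segment, which contains a point with $V\ne0$. Near that point the density is positive, $V$ has one sign, and $S$ has both. This is a contradiction.

So the support is a line, and $V$ is an affine function of $S$. Agreement of signs and $EV^2=1$ force $V=S$. Hence $(V_N,S_N)\to(G,G)$ along the full sequence, with all moments. Tilting gives, for each $R>0$,
$$\sup_{y\in\Gamma_N,\ |t|\le R}d_{\rm BL}\big(\mathcal L_{\nu_{y+tv}}(\Psi h/\sigma(y)),\ \mathcal N(t,1)\big)\to0 .\tag{7}$$

*Step 3: the scale is asymptotically non-random.* Let $y_N,y_N'\in\Gamma_N$ with $|y_N-y_N'|\le R$. The density $d\nu_{y_N'}/d\nu_{y_N}$ is $e^U/Ee^U$, where $U$ is a multiple, at most $R$, of a centred contracted variable. It is therefore bounded in $L^2(\nu_{y_N})$. By Step 2, $V_N-S_N\to0$ in $L^4(\nu_{y_N})$, and hence in $L^2(\nu_{y_N'})$.

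Now apply Step 2 at $y_N'$. Under $\nu_{y_N'}$, the variance of $S_N$ tends to $1$, and that of $V_N$ is $(1+o(1))\sigma(y_N')^2/\sigma(y_N)^2$. Thus $\sigma(y_N')/\sigma(y_N)\to1$.

Let $\sigma_N$ be a median of $\sigma(W)$. For large $N$, the sets $\Gamma_N\cap\{\sigma\le\sigma_N\}$ and $\Gamma_N\cap\{\sigma\ge\sigma_N\}$ each have probability at least $1/3$. By (G3), $W$ is within distance $R$ of both, except with a probability that vanishes as $R\to\infty$, uniformly in $N$. So $\sigma(W)/\sigma_N\overset P\to1$, and (7) finishes the proof. ∎

*Proof of Theorem 2.7.* If 3 holds, then $(q_N(p)-\hat\Psi_N)/\sigma_N\overset P\to\Phi^{-1}(p)$, and Slutsky's lemma gives 2. Clearly 2 implies 1.

Assume 1. By (5) and oddness of $T$, we have $\liminf\mathbb P(T(\varepsilon)>z_N)\ge\alpha/2$. Conditionally on the design, this probability is at most $\alpha/2+\sqrt{\Delta_N}$. So the conditional probability tends to $\alpha/2$ in probability. Every subsequence has a further subsequence along which it converges almost surely, and then Lemma A.2 applies for almost every design.

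For such designs, $\nu_\varepsilon$ and its median satisfy both limits in Definition 1.1. We may replace $\sigma_N$ by the conditional median of the interquartile range of $\mathcal L_{\nu_\varepsilon}(\Psi h)$, divided by $2\Phi^{-1}(3/4)$. This choice is asymptotically equivalent, measurable in the design, and independent of the subsequence. By dominated convergence, both limits hold unconditionally along the full sequence. By (4), the first limit transfers to $\Pi^N$, and the two medians differ by $o_P(\sigma_N)$. This gives 3. ∎

*Proof of Theorem 2.8.* The map $y\mapsto\int\Psi h\,d\nu_y$ from $\mathbb R^N$ to $\mathbb R^k$ is odd and continuous. Let $\mathcal Z$ be its zero set. For $y\in\mathcal Z$ and $\lambda\ne0$, the variable $\lambda^\top\Psi h$ is centred and log-concave under $\nu_y$. By (G1), $\nu_y(\lambda^\top\Psi h>0)\le\Phi(t_0)$. Lemma 2.2 then gives
$$\sup_{\lambda\ne0}\nu_\varepsilon(\lambda^\top\Psi h>0)\le\Phi\big(t_0+\operatorname{dist}(\varepsilon,\mathcal Z)\big).$$
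If $\Psi\theta_0\notin C_N(t)$, a separating hyperplane gives $\lambda\ne0$ with $\Pi^N(\lambda^\top\Psi h>0)\ge\Phi(t+t_0)$. By (4), this forces $\operatorname{dist}(\varepsilon,\mathcal Z)\ge t-o_P(1)$. Apply (G4) conditionally on the design. ∎

## Proofs for Section 3.1

*Proof of Theorem 3.1.* With $\mathbb I=\mathcal G$, we have $\Pi^N=\Pi^N_{\rm lin}$. Take $\mu$ and $\rho$ from the proof of Lemma 2.5 with $J=0$, a case which uses only $a\in\ell^1$. Then $\Delta_N\le4\pi(0)\|a\|_1$, and (5) gives Claim 1.

For Claim 2, it remains to check Hypothesis 1. Since $\Pi^N\le\nu_\varepsilon/\nu_\varepsilon(\rho)$, it suffices to show
$$\nu_\varepsilon(\|h\|_{\mathbb H}\ge\eta)\overset P\to0\ \text{ for all }\eta>0,\qquad1/\nu_\varepsilon(\rho)=O_P(1).$$

Choose $1\le b_j\to\infty$ with $\sum b_j\tau_j^2<\infty$. The sets $K_R=\{\sum b_jh_j^2\le R\}$ are compact, and Lemma 2.4 gives $\mathbb E\,\nu_\varepsilon(K_R^c)\lesssim1/R$. For each $\delta>0$, the mass $\mu(K_\delta)$ is bounded below uniformly in $\theta_0$. Indeed, Markov's inequality controls the tail coordinates, and the finitely many others have densities bounded below near $0$.

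The uniform law of large numbers on $K_R$ gives
$$\sup_{h\in K_R}\big|N^{-1}L_N(\mathcal Gh)+\tfrac12\mathbb E(\mathcal Gh)(X_1)^2\big|\overset P\to0 .$$
By injectivity and compactness, $\mathbb E(\mathcal Gh)(X_1)^2\ge\kappa>0$ on $K_R\cap\{\|h\|_{\mathbb H}\ge\eta\}$. It is at most $\kappa/2$ on $K_\delta$ for small $\delta$. So, with probability tending to one,
$$\nu_\varepsilon(K_R\cap\{\|h\|_{\mathbb H}\ge\eta\})\le e^{-N\kappa/8}/\mu(K_\delta).$$
Letting $R\to\infty$ gives the first assertion.

For $|t|\le\eta_0$, we have $\rho_j(t)\ge e^{-2L|a_j|}$. For each fixed $n$, the first assertion therefore yields
$$\nu_\varepsilon(\rho)\ge e^{-2L\|a\|_1}-o_P(1)-\sum_{j>n}\nu_\varepsilon(1-\rho_j).$$
By (3), the last sum has arbitrarily small expectation for large $n$. This gives the second assertion. ∎

*Proof of Theorem 3.2.* Cut $\mathbb N$ into consecutive finite blocks $B_m$, with last elements $n_m$, such that $R_m=\sum_{j\in B_m}|a_j|\ge m$. Let $p_m=\sum_{j\in B_m}\tau_ja_je_j$ and $\Psi_m=\langle\cdot,p_m\rangle/\|p_m\|^2$, so that $\Psi_m\theta_0=1$. Rotate the basis within each block to get an orthonormal basis $(e_i')$ with $e'_{n_m}=p_m/\|p_m\|$. Let $g_i$ be continuous functions with disjoint supports and supremum norm one. For any $\kappa_i\in(0,1]$, the map
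$$\mathcal G\theta=\sum_i\kappa_i\langle\theta,e_i'\rangle g_i$$
is bounded and injective. We choose the $\kappa_i$ inductively.

Suppose they are fixed for $i<n_m$, and set the others to zero for the moment. In this finite-dimensional linear model, the posterior of $(\langle\theta,e_i'\rangle)_{i<n_m}$ is consistent. Given these coordinates, $\Psi_m\theta$ has its conditional prior law. That law depends continuously on them, and at their true values it has density proportional to $e^{-R_m|t|}$. So $\Pi(\Psi_m\theta\ge1\mid\mathcal D_N)\overset P\to e^{-R_m}/2$.

Choose $N_m>N_{m-1}$ at which this posterior probability is less than $e^{-m}$ with probability greater than $1-1/m$. By dominated convergence, this remains true if $\sup_{i\ge n_m}\kappa_i$ is small enough. Impose that bound on all later choices. Once $e^{-m}<\alpha/2$, the coverage for $\Psi_m$ at sample size $N_m$ is at most $1/m$. ∎

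## Proofs for Section 3.2

We use Schauder theory [13] and the interpolation and product inequalities for Hölder norms [15, Appendix A]. Note that $r$ is not an integer, and that
$$r>(d+1)(d+2),\qquad r>\tfrac{5d+13}2 .\tag{8}$$
For $\theta=\theta_0+h\in\mathbb H$, write $w=u_\theta-u_{\theta_0}\in C^{r+1}(\bar{\mathcal X})$. Let $\mathcal L_0^{-1}$ invert $\nabla\cdot(e^{\theta_0}\nabla\,\cdot)$ with zero boundary values, and put
$$\mathbb Ih=-\mathcal L_0^{-1}\nabla\cdot(e^{\theta_0}h\nabla u_{\theta_0}),\qquad R_h=w-\mathbb Ih .$$
The prior is not rescaled, so we need estimates that are polynomial in $\theta$.

**Lemma A.3.** *Let $B=1+\|\theta\|_{C^1}+\|\theta\|_{C^r}^{1/r}$. With constants independent of $\theta\in\mathbb H$,*
$$\|e^{-h}-1\|_\infty\lesssim\|w\|_{C^2},\tag{9}$$
$$\|w\|_{C^{r+1}}\lesssim B^r(1+\|w\|_{C^2}).\tag{10}$$
*Moreover, if $\|h\|_\infty$ and $\|h'\|_\infty$ are small enough, then*
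$$\|\mathbb Ih\|_\infty+\|w\|_\infty\lesssim\|h\|_\infty,\qquad\|R_h-R_{h'}\|_\infty\lesssim(\|h\|_\infty+\|h'\|_\infty)\|h-h'\|_\infty.\tag{11}$$

*Proof.* Equation (1) reads
$$\Delta u+\nabla\theta\cdot\nabla u=fe^{-\theta}.$$
Following Richter [24], we view it as a first-order equation for $\theta$. Since $h$ vanishes on $\partial\mathcal X$, a non-zero maximum of $|e^{-h}-1|$ is attained at an interior point, where $\nabla h=0$. At that point,
$$fe^{-\theta_0}(e^{-h}-1)=\Delta w+\nabla\theta_0\cdot\nabla w .$$
This proves (9).

Interpolation gives $\|\theta\|_{C^k}\lesssim B^k$ for $1\le k\le r$. By the chain rule, $\|e^{-\theta}\|_{C^k}\lesssim B^k\|e^{-\theta}\|_\infty$ for integers $k\le r$, and by interpolation also for $k=r-1$. The Schauder estimate for $\Delta$ and the product inequality give, for $u=u_\theta$,
$$\|u\|_{C^{r+1}}\lesssim1+B^{r-1}\|e^{-\theta}\|_\infty+B^r\|u\|_{C^1}+B\|u\|_{C^r}.$$
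Now $B\|u\|_{C^r}\lesssim(B^r\|u\|_{C^1})^{1/r}\|u\|_{C^{r+1}}^{1-1/r}$, so Young's inequality lets us absorb the last term. By (9), $\|e^{-\theta}\|_\infty+\|u\|_{C^1}\lesssim1+\|w\|_{C^2}$. This proves (10).

Fix $p>d$. The operator $\mathcal L_0^{-1}\nabla\cdot$ is bounded from $L^p$ to $W^{1,p}_0$ [4], uniformly over the compact set $\Theta_0$. Put $S_hv=-\mathcal L_0^{-1}\nabla\cdot(e^{\theta_0}(e^h-1)\nabla v)$. Then $u_\theta=u_{\theta_0}+S_hu_\theta$, and $S_h$ has norm $\lesssim\|e^h-1\|_\infty$ on $W^{1,p}$. On a small ball of $C(\bar{\mathcal X})$, the Neumann series shows that $h\mapsto(1-S_h)^{-1}u_{\theta_0}\in W^{1,p}\subset C(\bar{\mathcal X})$ has bounded first and second derivatives. Its derivative at $0$ is $\mathbb I$, and (11) follows. ∎

Set
$$m=r+1,\qquad\Lambda=N^{1/(2r)},\qquad M=\Lambda^d,\qquad\delta_N=N^{-1/2}\Lambda^{d+3}.$$

**Lemma A.4.** *Fix $C_0>0$. With probability tending to one, the following holds for all $v\in C^m(\bar{\mathcal X})$ and $Q\in[\Lambda,\Lambda^{d+1}]$. If $L_N(v)\ge-M$ and $\sqrt N\|v\|_{C^m}\le C_0Q^{m+d/2}$, then*
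$$|v(X)|\lesssim Q^{d/2}\log N,\qquad\|v\|_{C^2}\lesssim N^{-1/2}Q^{d+2}\log N .$$

*Proof.* Let $x=|v(X)|$ and $b=d/(2m)$. On the event in (G5),
$$x^2\lesssim M+x^{1-b}\,Q^{(1+b)d/2}\log N .$$
Since $M\le Q^d$, the first bound follows.

A ball of radius $1/Q$ centred in $\bar{\mathcal X}$ has design probability $\gtrsim Q^{-d}$. By (8), $\sqrt NQ^{-d}\to\infty$ uniformly in $Q$. Balls form a Vapnik–Chervonenkis class, so with probability tending to one all these balls contain $\gtrsim NQ^{-d}$ design points. Comparing $v$ at the centre with its values at those points gives
$$\|v\|_\infty\lesssim N^{-1/2}Q^{d/2}x+Q^{-1}\|v\|_{C^1}.$$
By interpolation, $Q^{-k}\|v\|_{C^k}\le\delta\|v\|_\infty+C_\delta Q^{-m}\|v\|_{C^m}$ for $k=1,2$ and any $\delta>0$. Use $k=1$ to absorb the last term above, and then use $k=2$. We obtain
$$Q^{-2}\|v\|_{C^2}\lesssim N^{-1/2}Q^{d/2}x+Q^{-m}\|v\|_{C^m}\lesssim N^{-1/2}Q^d\log N.\qquad∎$$

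*Proof of Theorem 3.3. Step 1: a first localization.* We begin with the usual prior mass argument, as in [21]. Let $t_j=\xi_j-a_j$ and $J=\lceil N^{d/(2r+1/2)}\rceil$. The embedding $H_\Delta^{d/2+1/4}\subset C(\bar{\mathcal X})$ gives
$$\|h\|_\infty^2\lesssim\sum_jj^{-1-(2r+1/2)/d}\,t_j^2 .$$
The sum over $j>J$ has prior mean $\lesssim1/N$. Each event $\{|t_j|\le N^{-1/2}\}$ has prior probability $\gtrsim N^{-1/2}$. By independence and Markov's inequality, for large $C$ the set $U=\{\|h\|_\infty\le CN^{-1/2}\}$ satisfies
$$-\log\Pi^0(U)\lesssim J\log N=o(M).$$
On $U$ we have $|w(X)|\lesssim1$ by (11). Jensen's inequality now gives
$$\int e^{L_N(w)}\,d\Pi^0\ge\Pi^0(U)\,e^{-O_P(1)}=e^{-o_P(M)} .$$

Let $\Theta_N=\{h:\|h\|_{\mathbb H}\le M,\ L_N(w)\ge-M\}$. By (G1), $\Pi^0(\|h\|_{\mathbb H}>t)\lesssim e^{-c_1t}$ for some $c_1>0$. Since $\mathbb Ee^{L_N(w)}=1$,
$$\mathbb E\int_{\Theta_N^c}e^{L_N(w)}\,d\Pi^0\lesssim e^{-c_1M}+e^{-M}.$$
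Hence there is $c>0$ such that, with probability tending to one,
$$\Pi^N(\Theta_N^c)\le e^{-cM}.\tag{12}$$

*Step 2: $\Theta_N$ lies in a small convex set.* Work on the event of Lemma A.4, with $C_0$ and $N$ large, and let $h\in\Theta_N$. By (9), there is $\eta_1>0$ such that $\|w\|_{C^2}\le\eta_1$ implies $\|e^{-h}-1\|_\infty\le1/2$.

Suppose $\|w\|_{C^2}>\eta_1$, and put $v=\eta_1w/\|w\|_{C^2}$. As $L_N$ is concave and $L_N(0)=0$, we have $L_N(v)\ge-M$. Since $B\lesssim M$, (10) gives $\sqrt N\|v\|_{C^m}\lesssim\sqrt NM^r=\Lambda^{(d+1)r}$. Lemma A.4 with $Q=\Lambda^{d+1}$ yields
$$\eta_1\lesssim\Lambda^{(d+1)(d+2)-r}\log N,$$
which contradicts (8).

So $\|w\|_{C^2}\le\eta_1$. Then $\|h\|_\infty\le1$ and $\|h\|_\infty\lesssim\|w\|_{C^2}$. Interpolation improves the bound on $B$ to $B\lesssim M^{1/r}$, and (10) gives $\sqrt N\|w\|_{C^m}\lesssim\Lambda^{r+d}$. Take $Q=\Lambda^{1+1/(2d+4)}$, for which $Q^{m+d/2}\ge\Lambda^{r+d}$ by (8). Lemma A.4 gives
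$$\|h\|_\infty\lesssim N^{-1/2}\Lambda^{d+5/2}\log N=o(\delta_N),\qquad|w(X)|\lesssim\Lambda^{d/2+1/4}.$$
By (8), we also have
$$\kappa_N:=\Lambda^{(d+1)/2}\sqrt N\,\delta_N^2=\Lambda^{(5d+13)/2-r}\to0 .$$
Since $|Ah|\le|w(X)|+|R_h(X)|$ and $|R_h(X)|\lesssim\sqrt N\delta_N^2$, we conclude that
$$\Theta_N\subset K:=\big\{h:\ \|h\|_{\mathbb H}\le M,\ \|h\|_\infty\le\delta_N,\ |Ah|\le\Lambda^{(d+1)/2}\big\}.$$
Together with (12), this proves Hypothesis 1 and the bound on the diameter.

*Step 3: linearization.* We have
$$L_N(w)-L_N(\mathbb Ih)=\langle\varepsilon,R_h(X)\rangle-\langle Ah,R_h(X)\rangle-\tfrac12|R_h(X)|^2 .$$
By (11), the last two terms are $O(\kappa_N)$ on $2K$. Given the design, the first term is a centred Gaussian process that vanishes at $0$. On $2K$, its increments have standard deviation $\lesssim\sqrt N\delta_N\|h-h'\|_\infty$. The set $2K$ lies in a $C^r$ ball of radius $\lesssim M$, so its supremum-norm entropy at scale $t$ is $\lesssim(M/t)^{d/r}$. Dudley's inequality and $M/\delta_N\le\Lambda^r$ bound the expected supremum by a multiple of
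$$\sqrt N\,\delta_N^2\,(M/\delta_N)^{d/(2r)}\le\kappa_N .$$
Therefore
$$\sup_{h\in2K}|L_N(w)-L_N(\mathbb Ih)|\overset P\to0.\tag{13}$$

It remains to show that $\Pi^N_{\rm lin}$ also concentrates on $K$. This measure is log-concave and $K$ is closed and convex, so $F(t)=\Pi^N_{\rm lin}(tK)$ is log-concave in $t>0$. By (12) and (13), with probability tending to one,
$$\frac{F(2)-F(1)}{F(1)}\le2\,\frac{\Pi^N(K^c)}{\Pi^N(K)}\le3e^{-cM}.$$
Concavity of $\log F$ then gives
$$F(N^3)\le F(1)\,(1+3e^{-cM})^{N^3}=(1+o(1))F(1).$$

For large $N$, the set $N^3K$ contains $\{\|h\|_{\mathbb H}\le N^2\}$. The density of $\Pi^N_{\rm lin}$ with respect to $\Pi^0$ is proportional to $e^{-|\varepsilon-Ah|^2/2}\le1$. When $|\varepsilon|\le2\sqrt N$, this function is at least $e^{-CN}$ on a fixed ball of prior mass at least $1/2$. So $1-F(N^3)\lesssim e^{CN-c_1N^2}$, and $F(1)\overset P\to1$.

Both posteriors thus give mass $1-o_P(1)$ to $K$, and (13) proves Hypothesis 2. ∎

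## General Results

Let $\gamma_n$ be the standard Gaussian measure on $\mathbb R^n$, and let $E^z$ be the $z$-neighbourhood of a set $E$.

**(G1) Log-concave measures** [8, 23]. A finite Borel measure on $\mathbb H$ is log-concave if $\mu((1-t)B+tB')\ge\mu(B)^{1-t}\mu(B')^t$ for compact $B,B'$ and $t\in(0,1)$. This holds if and only if each finite-dimensional linear image is a point mass or has a log-concave density on an affine subspace.

The property is preserved by products, continuous affine maps, weak limits, and multiplication by bounded continuous log-concave functions. The convolution of a log-concave function with a log-concave measure is log-concave.

If $\mu$ is a log-concave probability measure and $q$ is a continuous seminorm, then $\int q\,d\mu<\infty$ and $\mu(q>t\int q\,d\mu)\le Ce^{-ct}$, with universal constants. A real log-concave variable exceeds its mean with probability at most $1-1/e$. This is Grünbaum's inequality; see [18, Lemma 5.4].

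**(G2) Caffarelli's theorem in dimension one** [10]. If $\varrho$ is a log-concave measure on $\mathbb R$ and $s_0\in\mathbb R$, then the probability measure proportional to $e^{-(s-s_0)^2/2}\varrho(ds)$ is the image of $\gamma_1$ under a non-decreasing 1-Lipschitz map.

**(G3) Gaussian isoperimetry** [9] **and its stability** [7, Theorem 1]. If $\gamma_n(E)\ge\Phi(s)$, then $\gamma_n(E^z)\ge\Phi(s+z)$ for $z>0$. There is a universal $c>0$ such that, if $n\ge2$ and $\gamma_n(E)=1/2$, then
$$\gamma_n(E^z)-\Phi(z)\ge c\,z\,e^{-(z+4)^2/2}\min_{|v|=1}\gamma_n\big(E\,\triangle\,\{\langle v,\cdot\rangle<0\}\big)^2 .$$

**(G4) Gromov's waist inequality for odd maps**, in the form of Akopyan and Karasev [3, Theorem 4.2]. If $k<n$ and $F:\mathbb R^n\to\mathbb R^k$ is odd and continuous, then $\gamma_n\big((F^{-1}(0))^t\big)\ge\mathbb P(\chi_k^2\le t^2)$ for all $t>0$.

**(G5) A weighted maximal inequality.** Let $\mathcal X$ be smooth and $m>d/2$. With probability tending to one, every $v\in C^m(\bar{\mathcal X})$ satisfies
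$$|\langle\varepsilon,v(X)\rangle|\le|v(X)|^{1-\frac d{2m}}\big(\sqrt N\|v\|_{C^m}\big)^{\frac d{2m}}\log N .$$
This is [26, Lemma 8.4], applied conditionally on the design to the unit ball of $C^m$, whose supremum-norm entropy at scale $t$ is $\lesssim t^{-d/m}$.
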